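\documentclass[11pt]{amsart}
\usepackage{mathptmx, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\to{\longrightarrow}
\def\D{\Delta}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\adj{\operatorname{adj}}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}

\def\frakh{\mathfrak{h}}
\def\frakp{\mathfrak{p}}
\def\fraks{\mathfrak{s}}

\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\ZZ{\mathbb{Z}}
\def\OO{\mathcal{O}}

\begin{document}
\title{The representation growth of a special linear group}
\author{Claude}
\date{Autonomous unpublished manuscript}

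\begin{abstract}
The abscissa of convergence of the representation zeta function of a group is the exponent with which its number of irreducible representations grows. For $n\ge3$, we prove that this exponent is at most $1$ for $\SL_n(\ZZ)$, and less than $1$ for $\SL_n(\ZZ_p)$. This replaces the known bound $2$ by the best possible bound that is independent of $n$. The same results hold over global and local fields of positive characteristic not dividing $n$.
\end{abstract}

\maketitle

\section{Introduction}
Fix $n\ge3$, and count the irreducible complex representations of $\SL_n(\ZZ)$ that have dimension at most $N$. We show that there are $O(N^{1+\varepsilon})$ of them, for each $\varepsilon>0$.

That the count is polynomial in $N$ is a theorem of Lubotzky and Martin~\cite{LM}. The systematic study of the exponent was begun by Larsen and Lubotzky~\cite{LL}, in the following terms:

\begin{definition}
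Let $\Gamma$ be a group for which the number $r_N(\Gamma)$ of isomorphism classes of irreducible complex representations of dimension at most $N$ is finite for each $N$. Representations of a profinite group are required to be continuous. The \emph{representation zeta function} of $\Gamma$ is
\[
\zeta_\Gamma(s)\ =\ \sum_\pi(\dim\pi)^{-s}\,,
\]
the sum being over the classes of finite-dimensional irreducible representations. Its abscissa of convergence is denoted $\alpha(\Gamma)$. When the sum has infinitely many terms,
\[
\alpha(\Gamma)\ =\ \limsup_{N\to\infty}\frac{\log r_N(\Gamma)}{\log N}\,.
\]
\end{definition}

For special linear groups, exact values are available only in small rank. Jaikin-Zapirain~\cite{JZ} found that $\alpha(\SL_2(\ZZ_p))=1$ for odd $p$, and Avni, Klopsch, Onn, and Voll~\cite{AKOV} proved that
\begin{equation}
\label{eqn:three}
\alpha(\SL_3(\ZZ_p))=2/3\qquad\text{and}\qquad\alpha(\SL_3(\ZZ))=1\,.
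\end{equation}
Larsen and Lubotzky obtained the lower bound $\alpha(\SL_n(\ZZ_p))\ge1/15$ for all $n$, leaving open whether there is an upper bound independent of $n$.

Aizenbud and Avni showed that there is one: they proved the bound $22$, first for $\SL_n(\ZZ_p)$ in~\cite{AA1}, and then for $\SL_n(\ZZ)$ in~\cite{AA2}. Their method relates the convergence of the local zeta functions at $s=2g-2$ to the singularities of the variety of representations of a surface group of genus $g\ge2$. Budur~\cite{Budur} proved that these singularities are rational already for $g=2$, and concluded that
\[
\alpha(\SL_n(\ZZ_p))<2\qquad\text{and}\qquad\alpha(\SL_n(\ZZ))\le2\,;
\]
see Herbig, Schwarz, and Seaton~\cite{HSS} for other semisimple groups. The value $2$ is the smallest that this criterion can give. To our knowledge, it has remained the best bound valid for all $n$, and no bound independent of $n$ has been available in a fixed positive characteristic. We determine the optimal bound:

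\begin{theorem}
\label{theorem:main}
Let $n\ge3$. The fields below have characteristic zero, or prime characteristic not dividing $n$.
\begin{enumerate}
\item Let $\OO$ be the ring of integers of a nonarchimedean local field, with residue field $\FF_q$, and let $k$ be the index of the $n$-th powers in $\OO^\times$. Then
\[
\alpha(\SL_n(\OO))\ \le\ 1-\frac{2}{n^2}\qquad\text{and}\qquad\zeta_{\SL_n(\OO)}(1)\ \le\ 1+\frac{Ck^3}{q}\,,
\]
where $C$ depends only on $n$.
\item Let $A$ be a ring of $S$-integers in a global field. Then
\[
\alpha(\SL_n(A))\ \le\ 1\,.
\]
\end{enumerate}
\end{theorem}

In view of~\eqref{eqn:three}, the maximum of $\alpha(\SL_n(\ZZ))$ over $n\ge3$ is exactly $1$. Likewise, for odd $p$, the maximum of $\alpha(\SL_n(\ZZ_p))$ over $n\ge2$ is $1$, and it is attained only at $n=2$. When the characteristic divides $n$, we obtain the weaker bound $1+2/(n-1)$; see Remark~\ref{remark:inseparable}.

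The main tool comes from the computation of $F$-pure thresholds of determinantal ideals by Miller, Singh, and Varbaro~\cite{MSV}. They multiply the minors that lie along the diagonals of a generic matrix, and bound the threshold using the fact that this product has a square-free initial form. Here a product of the same shape occurs as a maximal minor of the differential of a commutator map. Its initial form controls the number of pairs of matrices whose commutator lies in a certain unipotent group, uniformly in $\OO$. Counting commutators in order to estimate zeta functions is the strategy of~\cite{AA1}. To reach $s=1$, we use a single commutator, and weight the count by characters of the unipotent group.

\section{The estimates}

By a formula of Frobenius, an element $g$ of a finite group $G$ can be written as $xyx^{-1}y^{-1}$ in exactly
\[
N(g)\ =\ \#G\cdot\sum_\chi\frac{\chi(g)}{\chi(1)}
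\]
ways, where $\chi$ runs over the irreducible characters of $G$; see~\cite[Problem~3.10]{Isaacs}. The following consequence is what we use.

\begin{theorem}[Frobenius]
\label{theorem:Frobenius}
Let $H$ be a subgroup of a finite group $G$, and let $\psi\colon H\to\CC^\times$ be a homomorphism. Then
\[
\sum_\chi\frac{\langle\chi|_H,\psi\rangle}{\chi(1)}\ \le\ \frac{\#\{(x,y)\in G^2\mid xyx^{-1}y^{-1}\in H\}}{\#G\cdot\#H}\,.
\]
\end{theorem}

\begin{proof}
The left hand side equals $(\#G\cdot\#H)^{-1}\sum_{h\in H}\overline{\psi(h)}N(h)$, and each $\psi(h)$ has absolute value $1$.
\end{proof}

From now on, $\OO$ is the ring of integers of a nonarchimedean local field of arbitrary characteristic, with uniformizer $t$ and residue field $\FF_q$. The absolute value is normalized by $|t|=1/q$, and $\OO^d$ carries the Haar measure of total mass $1$. We fix an integer $\ell\ge1$, and put $R=\OO/t^\ell\OO$.

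The first lemma plays the role that Frobenius powers play in~\cite{MSV}: it turns a square-free initial form into an estimate. We read $1/0$ as infinity.

\begin{lemma}
\label{lemma:initial}
Let $f\in\OO[z_1,\dots,z_d]$ have initial form $\pm z_1\cdots z_d$ for the lexicographical order with $z_1>\dots>z_d$. For each positive integer $L$, one has
\[
\int_{\OO^d}\min\big\{q^L,\,|f(z)|^{-1}\big\}\,dz\ \le\ (L+1)^d\,.
\]
\end{lemma}

\begin{proof}
The case $d=0$ is clear. For $d\ge1$, write $f=z_1g+h$, where $g$ and $h$ do not involve $z_1$, and $g$ has initial form $\pm z_2\cdots z_d$. Fix values of $z_2,\dots,z_d$, and set $M=\min\{q^L,|g|^{-1}\}$, so that $M\ge1$. By induction, it is enough to show that the integral with respect to $z_1$ is at most $(L+1)M$.

If $g=0$, the integrand is at most $M$. Otherwise $|f|=|g|\cdot|z_1-a|$, with $a=-h/g$. Where $|z_1-a|\ge1$, the integrand is at most $M$. For $1\le i<L$, the set where $|z_1-a|=q^{-i}$ has measure at most $q^{-i}$, and the integrand there is at most $q^iM$. The remaining set has measure at most $q^{-L}$. Hence each of these $L+1$ sets contributes at most $M$.
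\end{proof}

The second lemma bounds the number of solutions of a system of equations in terms of its Jacobian matrix.

\begin{lemma}
\label{lemma:Jacobian}
Let $\Phi\colon R^d\to R^e$ be given by polynomials of degree at most $b$, where $b\ge1$, and let $K>0$. The number of $z\in R^d$ for which $\Phi(z)=0$, and the image of the differential $d\Phi_z\colon R^d\to R^e$ has at least $K$ elements, is at most
\[
2^{d+e}\,b^d\,q^{d\ell}/K\,.
\]
\end{lemma}

\begin{proof}
Lift the polynomials to $\OO$ without increasing their degrees, and let $E\subseteq\OO^d$ be the inverse image of the set being counted. We need to show that $E$ has measure at most $2^{d+e}b^d/K$.

For $z\in E$, let $t^{a_1},\dots,t^{a_j}$ be those elementary divisors of the Jacobian matrix at $z$ that have exponent less than $\ell$. Modulo $t^\ell$, the image of this matrix has $q^{j\ell-a_1-\dots-a_j}$ elements. Moreover, some size $j$ minor $\delta$ of the Jacobian matrix satisfies $|\delta(z)|=q^{-a_1-\dots-a_j}$. Thus,
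\begin{equation}
\label{eqn:minor}
|\delta(z)|\ \ge\ Kq^{-j\ell}\,.
\end{equation}
There are at most $2^{d+e}$ minors, the empty one included. It therefore suffices to show, for a fixed $\delta$, that the part of $E$ where~\eqref{eqn:minor} holds has measure at most $b^j/K$. If $j=0$, this part is empty unless $K\le1$.

Suppose $j\ge1$, and fix values for the $d-j$ variables that do not index columns of~$\delta$. The components of $\Phi$ that index the rows of $\delta$ define a map $\Psi\colon\OO^j\to\OO^j$ with Jacobian determinant $\delta$. By B\'ezout's theorem, each fiber of $\Psi$ has at most $b^j$ points where $\delta\neq0$, these being isolated solutions. Near such a point, $\Psi$ is an analytic isomorphism that scales measure by $|\delta|$; see~\cite[Section~7.4]{Igusa}. Consequently,
\[
\int_{\Psi^{-1}(t^\ell\OO^j)}|\delta|\ \le\ b^jq^{-j\ell}\,.
\]
The subset of $\Psi^{-1}(t^\ell\OO^j)$ where~\eqref{eqn:minor} holds thus has measure at most $b^j/K$. Now integrate over the other $d-j$ variables.
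\end{proof}

\begin{notation}
\label{notation}
Fix $n\ge3$, and set $c=n(n+1)/2$. The letter $C$ stands for positive constants that depend only on $n$, and may change from line to line. For matrices $y$ and~$\xi$, we write $[y,\xi]=y\xi-\xi y$.

Let $G=\GL_n(R)$, let $U$ be the group of upper triangular matrices in $G$ with diagonal entries $1$, and set
\[
H\ =\ \{u\in U\mid u_{12}=0\}\,.
\]
Then $H=1+\frakh$, where $\frakh$ is a free direct summand of $M_n(R)$ of rank $n^2-c-1$. The annihilator of $\frakh$ under the trace pairing is
\[
\frakp\ =\ \{\xi\mid \xi_{ij}=0\text{ whenever }i>j\text{ and }(i,j)\neq(2,1)\}\,.
\]
This is a subring of $M_n(R)$ containing $H$. Its quotient $\overline{\frakp}$ by the scalar matrices is a free $R$-module of rank $c$. We use the same symbols for the modules defined in this way over other commutative rings.

Next, let $Y$ be the $n\times n$ matrix that has indeterminates $y_{ij}$ in the following $c$ positions, and zeros elsewhere. If $n=3$, the positions are those in the first and third rows. If $n\ge4$, they are $(1,2)$, and all $(i,j)$ with $i\ge j$ other than $(n,n)$. Initial forms are taken for the lexicographical order in which the indeterminates decrease as $Y$ is read row by row, from left to right.
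\end{notation}

\begin{lemma}
\label{lemma:minors}
The matrix of the linear map
\[
\overline{\frakp}\to M_n(\ZZ[Y])\,,\qquad\xi\longmapsto[Y,\xi]
\]
has a size $c$ minor $\D$ whose initial form is, up to sign, the product of the $c$ indeterminates.
\end{lemma}

\begin{proof}
Suppose first that $n\ge4$. Represent elements of $\overline{\frakp}$ by matrices with $\xi_{nn}=0$, and let $\xi_j$ denote the $j$-th column of $\xi$. Set $Y_j=Y-y_{jj}\cdot1$ for $j<n$, and $Y_n=Y$. The $j$-th column of $[Y,\xi]$ is
\[
Y_j\,\xi_j\ -\ \sum_{i>j}y_{ij}\,\xi_i\,,
\]
except that for $j=2$ there is an additional term $-y_{12}\xi_1$, which is zero outside the first two rows. Select the following entries of $[Y,\xi]$:
\begin{itemize}
\item in column $1$, those in rows $1$ and $n$;
\item in column $j$, for $2\le j\le n-1$, those in the last $j$ rows;
\item in column $n$, those in the first $n-1$ rows.
\end{itemize}
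The number of entries selected in column $j$ is the number of free coordinates of $\xi_j$. As $n\ge4$, these entries involve only the $\xi_i$ with $i\ge j$. The resulting $c\times c$ submatrix is hence block triangular. Writing $[\,\text{rows}\mid\text{columns}\,]_j$ for a minor of $Y_j$, its determinant is
\[
\D\ =\ \pm\,[1,n\mid1,2]_1\cdot\prod_{j=2}^{n-1}[n-j+1,\dots,n\mid1,\dots,j]_j\cdot[1,\dots,n-1\mid1,\dots,n-1]_n\,.
\]

The first factor is $-y_{12}y_{n1}$. We claim that the initial form of each of the others is the product of the entries on its leading diagonal. Consider the submatrix defining such a factor, or one obtained from it by deleting equally many initial rows and columns. Its upper left entry is an indeterminate that occurs nowhere else in this submatrix, and that is larger than every other indeterminate occurring there. Indeed, for $2\le j\le n-1$, the subtraction of $y_{jj}$ affects the submatrix only if it meets the diagonal of $Y$; in that case it contains the position $(j,j)$, which is not its upper left corner. The claim follows by repeatedly taking the coefficient of the upper left entry.

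The factor with index $j$, for $2\le j\le n-1$, thus contributes the $y_{ab}$ with $a-b=n-j$, and the last factor contributes $y_{11},\dots,y_{n-1,n-1}$. Each indeterminate appears exactly once.

Now let $n=3$, and use representatives with $\xi_{22}=0$. The $(2,2)$ and $(2,3)$ entries of $[Y,\xi]$ are
\[
-y_{12}\xi_{21}-y_{32}\xi_{23}\qquad\text{and}\qquad-y_{13}\xi_{21}-y_{33}\xi_{23}\,.
\]
Modulo $\xi_{21}$ and $\xi_{23}$, the $(3,3)$ entry is $y_{31}\xi_{13}$. Modulo $\xi_{13}$ as well, the $(1,3)$, $(1,2)$, and $(3,2)$ entries are
\[
y_{13}(\xi_{33}-\xi_{11})\,,\qquad y_{11}\xi_{12}-y_{12}\xi_{11}\,,\qquad y_{31}\xi_{12}-y_{32}\xi_{33}\,.
\]
These six entries give the minor
\[
\D\ =\ \pm\,y_{31}\,(y_{11}y_{32}-y_{12}y_{31})\,(y_{12}y_{33}-y_{13}y_{32})\,y_{13}\,,
\]
which has the required initial form.
\end{proof}

\begin{example}
For $n=3$, the polynomial $\D$ is, up to sign, the product called $\D_0$ in~\cite{MSV}, formed from the two nonzero rows of $Y$. For $n=4$, it is, up to sign,
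\[
y_{12}\,y_{41}\cdot
\begin{vmatrix}y_{31}&y_{32}\\ y_{41}&y_{42}\end{vmatrix}\cdot
\begin{vmatrix}y_{21}&y_{22}-y_{33}&0\\ y_{31}&y_{32}&0\\ y_{41}&y_{42}&y_{43}\end{vmatrix}\cdot
\begin{vmatrix}y_{11}&y_{12}&0\\ y_{21}&y_{22}&0\\ y_{31}&y_{32}&y_{33}\end{vmatrix}\,,
\]
with initial form $y_{12}\,y_{41}\cdot y_{31}\,y_{42}\cdot y_{21}\,y_{32}\,y_{43}\cdot y_{11}\,y_{22}\,y_{33}$.
\end{example}

We are now able to count commutators.

\begin{proposition}
\label{proposition:count}
Let $P$ be the set of pairs $(x,y)\in G^2$ with $xyx^{-1}y^{-1}\in H$. Then
\[
\frac{\#P}{\#G\cdot\#H}\ \le\ C\,\ell^c\,q^\ell\,.
\]
\end{proposition}

\begin{proof}
For $y\in M_n(R)$, let $\kappa(y)$ be the number of $\xi\in\overline{\frakp}$ with $[y,\xi]=0$. We begin by showing that
\begin{equation}
\label{eqn:average}
q^{-n^2\ell}\sum_{y\in M_n(R)}\kappa(y)\ \le\ (c\ell+1)^c\,.
\end{equation}
Let $\fraks\cong R^c$ be the module of matrices obtained by specializing $Y$. For a fixed $\xi$, the proportion of elements of $\fraks$ that commute with $\xi$ is $1/\#[\fraks,\xi]$, and similarly for $M_n(R)$. Therefore
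\[
q^{-n^2\ell}\sum_{y\in M_n(R)}\kappa(y)\ =\ \sum_{\xi\in\overline{\frakp}}\frac{1}{\#[M_n(R),\xi]}\ \le\ \sum_{\xi\in\overline{\frakp}}\frac{1}{\#[\fraks,\xi]}\ =\ q^{-c\ell}\sum_{y\in\fraks}\kappa(y)\,.
\]
Suppose $z\in\OO^c$ reduces to $y\in\fraks$. Then $\kappa(y)$ is at most the size of the kernel, modulo~$t^\ell$, of a $c\times c$ matrix over $\OO$ with determinant $\D(z)$. By the theory of elementary divisors,
\[
\kappa(y)\ \le\ \min\big\{q^{c\ell},\,|\D(z)|^{-1}\big\}\,.
\]
Lemmas~\ref{lemma:initial} and~\ref{lemma:minors} now give~\eqref{eqn:average}.

For $(x,y)\in P$, set $y'=xyx^{-1}$ and $g=y'y^{-1}$. The involution $(x,y)\mapsto(x^{-1},y')$ of $G^2$ interchanges $y$ and $y'$, and replaces $g$ by $g^{-1}$, so it preserves $P$. It follows that at least half of the pairs in $P$ satisfy
\begin{equation}
\label{eqn:half}
\kappa(y')\ \le\ \kappa(y)\,.
\end{equation}

Fix $y\in G$, and consider the polynomial map of degree at most $n$ given by
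\[
\Phi\colon M_n(R)\to M_n(R)/\frakh\,,\qquad x\longmapsto x\,y\,\adj(x)\,y^{-1}-\det(x)\cdot1\,.
\]
For invertible $x$, one has $\Phi(x)=\det(x)(g-1)$, so $\Phi(x)=0$ precisely when $(x,y)\in P$. At such a point $g-1\in\frakh$, and hence
\[
d\Phi_x(wx)\ =\ \det(x)\,[w,y']\,y^{-1}\qquad\text{ for }w\in M_n(R)\,.
\]
The trace pairing identifies the dual of $M_n(R)/\frakh$ with $\frakp$. For $\xi\in\frakp$, we have
\[
\tr\big(\xi\,[w,y']\,y^{-1}\big)\ =\ \tr\big(w\,(g\xi-y^{-1}\xi y')\big)\ =\ \tr\big(w\,(y')^{-1}[y',g\xi]\big)\,.
\]
Thus, up to automorphisms of its source and target, the transpose of $d\Phi_x$ is the map $\xi\mapsto[y',g\xi]$. A matrix over $R$ and its transpose have images of equal size, and $g\frakp=\frakp$. The image of $d\Phi_x$ therefore has
\[
\#[y',\frakp]\ =\ q^{c\ell}/\kappa(y')
\]
elements.

Apply Lemma~\ref{lemma:Jacobian} with $K=q^{c\ell}/\kappa(y)$. It shows that at most $Cq^{(n^2-c)\ell}\kappa(y)$ matrices $x$ satisfy both $(x,y)\in P$ and~\eqref{eqn:half}. Summing over $y$, and using~\eqref{eqn:average},
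\[
\#P\ \le\ C\,\ell^c\,q^{(2n^2-c)\ell}\,.
\]
Since $\#G\ge q^{n^2\ell}/4$ and $\#H=q^{(n^2-c-1)\ell}$, the assertion follows.
\end{proof}

To apply Theorem~\ref{theorem:Frobenius}, we need characters of $H$ that occur with high multiplicity. Call a representation of $G$ or of $\SL_n(R)$ \emph{primitive} if the subgroup
\[
N\ =\ \{1+aE_{12}\mid a\in t^{\ell-1}R\}
\]
acts nontrivially; here the $E_{ij}$ are the matrix units. Fix an additive character $\theta$ of $R$ that is nontrivial on $t^{\ell-1}R$. Each additive character of $R$ then has the form $a\mapsto\theta(ba)$, for a unique $b\in R$. The proof below is the usual construction of degenerate Whittaker vectors, as in~\cite{Zelevinsky} for finite fields.

\begin{lemma}
\label{lemma:Whittaker}
Let $V$ be a primitive representation of $G$. There exist elements $b_2,\dots,b_{n-1}$ of $\{1,t,\dots,t^\ell\}$ such that the character
\[
\psi(u)\ =\ \theta(b_2u_{23}+\dots+b_{n-1}u_{n-1,n})
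\]
of $H$ occurs in $V$ with multiplicity at least $q^\ell/2$.
\end{lemma}

\begin{proof}
For $1\le i<n$, let $U_i\cong R^{n-i}$ be the group of matrices $1+\sum_{j>i}a_jE_{ij}$, and let $L_i$ be the copy of $\GL_{n-i}(R)$ in the lower right corner of $G$. Characters of $U_i$ correspond to vectors in $R^{n-i}$. Each is conjugate under $L_i$ to one of the form $u\mapsto\theta(b_iu_{i,i+1})$, with $b_i\in\{1,t,\dots,t^\ell\}$.

We choose $b_1,\dots,b_{n-1}$ successively, so that the subspace $V_i$ on which $U_1,\dots,U_i$ act by the corresponding characters is nonzero. Since $V$ is primitive, it contains a character of $U_1$ given by a vector with a unit entry, so we may take $b_1=1$. Suppose $V_i\neq0$, with $i<n-1$. For $j\le i$, conjugation by $U_{i+1}L_{i+1}$ preserves $U_j$, and does not change the $(j,j+1)$ entries of its elements. Hence $V_i$ is stable under $U_{i+1}L_{i+1}$. Taking an eigenvector of $U_{i+1}$ in $V_i$, and translating it by a suitable element of $L_{i+1}$, we obtain $b_{i+1}$ with $V_{i+1}\neq0$.

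On a nonzero vector $v\in V_{n-1}$, the group $U$ acts by
\[
u\ \longmapsto\ \theta(u_{12}+b_2u_{23}+\dots+b_{n-1}u_{n-1,n})\,.
\]
For $a\in R^\times$, it acts on $\diag(a^{-1},1,\dots,1)v$ by the same formula with $u_{12}$ replaced by $au_{12}$. These characters of $U$ are distinct, and all restrict to $\psi$ on $H$. Lastly, $\#R^\times\ge q^\ell/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Add the inequalities of Theorem~\ref{theorem:Frobenius} for the $(\ell+1)^{n-2}$ characters $\psi$ in Lemma~\ref{lemma:Whittaker}. Using Proposition~\ref{proposition:count}, this gives
\[
\frac{q^\ell}{2}\sum_{\chi\text{ primitive}}\frac{1}{\chi(1)}\ \le\ (\ell+1)^{n-2}\cdot C\,\ell^c\,q^\ell\,,
\]
where $\chi$ runs over the primitive irreducible characters of $G$. As $c+n-2\le n^2$, we have
\begin{equation}
\label{eqn:GL}
\sum_{\chi\text{ primitive}}\frac{1}{\chi(1)}\ \le\ C\,\ell^{n^2}\,.
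\end{equation}

Say that a nontrivial irreducible representation $\pi$ of $\SL_n(\OO)$ has \emph{level $\ell$} if $\ell$ is the least integer for which $\pi$ factors through $\SL_n(\OO/t^\ell\OO)$. Such a $\pi$ is primitive, because the conjugates of $N$ in $\SL_n(R)$ generate the kernel of reduction modulo~$t^{\ell-1}$. For $\ell=1$, this says that elementary matrices generate $\SL_n(\FF_q)$. For $\ell\ge2$, the kernel is the additive group of trace zero matrices over $\FF_q$, which is generated by the matrices $aE_{ij}$ with $i\neq j$, and their conjugates $a(E_{ij}+E_{jj}-E_{ii}-E_{ji})$.

In particular, $\pi$ contains a character of $U_1$ given by a vector in $R^{n-1}$ with a unit entry. Since $n\ge3$, the group $\SL_{n-1}(R)$ is transitive on these vectors, so all of them occur. Also $(\dim\pi)^2\le\#\SL_n(R)$. Hence,
\begin{equation}
\label{eqn:dimension}
q^\ell\ \le\ \tfrac12\,q^{(n-1)\ell}\ \le\ \dim\pi\ \le\ q^{n^2\ell/2}\,.
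\end{equation}

We pass from $G$ to $\SL_n(R)$ by Clifford theory; compare~\cite{HS}. Let $k_\ell$ be the index of the $n$-th powers in $R^\times$. The subgroup $G'=R^\times\cdot\SL_n(R)$ is normal in $G$, of index~$k_\ell$. A representation $\pi$ of level $\ell$ has $\#R^\times/k_\ell$ extensions to $G'$, obtained by extending the character by which $R^\times\cap\SL_n(R)$ acts. For each extension, choose an irreducible constituent $\chi$ of the induced representation of $G$. Then $\chi$ is primitive, and $\chi(1)\le k_\ell\dim\pi$. A given $\chi$ is chosen at most $k_\ell$ times, since the constituents of its restriction to $G'$ form a single orbit under $G/G'$. It follows that
\[
\frac{\#R^\times}{k_\ell}\sum_{\pi\text{ of level }\ell}\frac{1}{\dim\pi}\ \le\ k_\ell^2\sum_{\chi\text{ primitive}}\frac{1}{\chi(1)}\,,
\]
and so, by~\eqref{eqn:GL},
\begin{equation}
\label{eqn:SL}
\sum_{\pi\text{ of level }\ell}\frac{1}{\dim\pi}\ \le\ C\,k_\ell^3\,\ell^{n^2}q^{-\ell}\,.
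\end{equation}

Up to this point the characteristic has been arbitrary. Assume now that it does not divide $n$. Then $k$ is finite, and $k_\ell\le k$ for all $\ell$. Summing~\eqref{eqn:SL} over $\ell\ge1$, and adding the trivial representation, yields
\[
\zeta_{\SL_n(\OO)}(1)\ \le\ 1+Ck^3/q\,.
\]
For real $s<1$, the upper bound in~\eqref{eqn:dimension} shows that level $\ell$ contributes at most
\[
C\,k^3\,\ell^{n^2}q^{-\ell+(1-s)n^2\ell/2}
\]
to $\zeta_{\SL_n(\OO)}(s)$. The series thus converges for $s>1-2/n^2$, which proves~(1).

For~(2), the group $\SL_n(A)$ has finite congruence kernel by~\cite{BMS}. By the Euler factorization of Larsen and Lubotzky~\cite[Section~4]{LL}, its abscissa is that of the product
\begin{equation}
\label{eqn:Euler}
\zeta_{\SL_n(\CC)}(s)^m\cdot\prod_{v\notin S}\zeta_{\SL_n(\OO_v)}(s)\,.
\end{equation}
Here $m$ is the number of embeddings of the global field in $\CC$, and the $\OO_v$ are the completions of $A$ at its maximal ideals. The function $\zeta_{\SL_n(\CC)}$ counts rational representations, and has abscissa $2/n$ by~\cite[Theorem~5.1]{LL}.

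Let $s>1$. Each factor of~\eqref{eqn:Euler} is finite. For all but finitely many $v$, the integer $n$ is a unit in $\OO_v$, and then $k\le n$ by Hensel's lemma. For these $v$, writing $q_v$ for the size of the residue field, part~(1) and the lower bound in~\eqref{eqn:dimension} give
\[
\zeta_{\SL_n(\OO_v)}(s)-1\ \le\ q_v^{1-s}\big(\zeta_{\SL_n(\OO_v)}(1)-1\big)\ \le\ Cq_v^{-s}\,.
\]
Since $\sum_vq_v^{-s}$ converges for $s>1$, so does~\eqref{eqn:Euler}.
\end{proof}

\begin{remark}
\label{remark:inseparable}
When the characteristic divides $n$, the indices $k_\ell$ are unbounded. However, $k_\ell$ equals the number of $n$-th roots of unity in $R$, and hence is at most $nq^{\ell-1}$. For $s>1$, it follows from~\eqref{eqn:dimension} and~\eqref{eqn:SL} that
\[
\zeta_{\SL_n(\OO)}(s)-1\ \le\ C\,2^{s}q^{-3}\sum_{\ell\ge1}\ell^{n^2}q^{(2-(s-1)(n-1))\ell}\,.
\]
For fixed $s>1+2/(n-1)$, the right hand side is $O(q^{-3})$. Thus the local zeta functions and the product~\eqref{eqn:Euler} converge in this range, and the abscissas of $\SL_n(\OO)$ and $\SL_n(A)$ are at most $1+2/(n-1)$. We have not proved the bound $1$ in this case.
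\end{remark}

\end{document}
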